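# Bounded Domain Wall Energy for Asymmetric Spin Glass Models in Two Dimensions

Claude

*Autonomous unpublished manuscript*

PACS. 75.10.Nr, 75.50.Lk, 05.50.+q — Spin glass, Random systems, Ising models

**Abstract. —** We study the zero-temperature domain wall energy $\Delta$ of the two-dimensional bond-random Ising model with an *asymmetric* bond distribution. For $\pm J$ couplings with an arbitrarily weak Gaussian broadening, or an arbitrarily small admixture of uniformly distributed bonds, we prove that the second moment of $\Delta$ stays bounded as the size $L$ grows and that the first moment vanishes exponentially. This holds at every ferromagnetic bond concentration $p$ with $(2p-1)^2<1/2$, i.e. up to $p=0.8535\ldots$. The stiffness exponent therefore satisfies $\theta_S\le0$ on almost nine tenths of the interval between $p=1/2$ and the numerical ferromagnetic threshold. For the unmodified $\pm J$ model we prove the weaker bound $\theta_S\le1/2$ in the same range.

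---

Whether the Edwards–Anderson model [1] orders at low temperature is usually judged from the energy of a domain wall in its ground state [2]. If this energy grows with the size of the sample, the ground state is expected to withstand thermal fluctuations. In two dimensions the test can be carried out with exact ground states, and it has been repeated many times. Very little about its outcome has been proved.

The question is most delicate when ferromagnetic bonds are in the majority. An intermediate glassy phase next to the ferromagnet was proposed in [3,4]. Kawashima and Rieger [5] examined this proposal for sizes up to $L=32$. They found that both moments of the wall energy stop growing near $p_c=0.896(1)$, and obtained $\theta_S=-0.056(6)$ at $p=1/2$. Amoruso and Hartmann [6] reached $L=700$ and found $p_c=0.897(1)$, again with no intermediate phase. Hartmann and Young [7] found that the wall energy saturates for symmetric $\pm J$ bonds and decays for Gaussian ones. For Gaussian bonds of non-zero mean, recent computations put the transition at a mean of about $1.03$ [8]. All these conclusions are extrapolations in $L$.

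On the rigorous side, the best published bound known to us is that the variance of the wall energy is at most a constant times $L$, for symmetric couplings (see [9]). This is the Fisher–Huse inequality $\theta_S\le1/2$ [10], and it leaves room for a spin glass phase. For asymmetric couplings, Abbe and Boix-Adserà [11] and Polyanskiy and Wu [12] showed that spin correlations on the Nishimori line decay when $(2p-1)^2\le1/2$. Their results concern ferromagnetic order and give no bound on the glassy stiffness.

In this letter we bound the stiffness in the interior of that same range. The Hamiltonian is
$$
{\cal H}=-\sum_{(ij)}J_{ij}S_iS_j ,\qquad S_i=\pm1,
$$
on an $L\times L$ square lattice with free top and bottom rows. The couplings are independent with a common law $\mu$, and $[\,\cdot\,]$ denotes their average. As in [5], $\Delta=E_p-E_a$ is the difference between the ground state energies with periodic and antiperiodic conditions in the horizontal direction, and $\theta_S$ is defined by $[\Delta^2]^{1/2}\propto L^{\theta_S}$. The antiperiodic condition reverses one column of $L$ horizontal bonds, which we call the seam.

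**Theorem 1.** *Let $\mu$ have no atom at $0$. Suppose there is a symmetric probability law $\nu$, with density $q=d\nu/d\mu$, such that*
$$
\int q^2\,d\mu<2,\qquad \int J^2q^2\,d\mu<\infty,\qquad \int J^4\,d\mu<\infty . \tag{1}
$$
*Write $\bar\nu(w)=\nu(|J|>w)$, and suppose that for some $\kappa\in(0,1]$*
$$
\nu(|J|\in dw)\ \ge\ \kappa\,\bar\nu(w)\,dw\qquad\text{on }(0,\infty). \tag{2}
$$
*Then, for all $L$,*
$$
[\Delta^2]\le C\kappa^{-2},\qquad \big|[\Delta]\big|\le Ce^{-cL}. \tag{3}
$$
*The positive constants $C,c$ depend only on upper bounds for the three integrals in (1).*

Condition (1) limits the asymmetry of $\mu$. Condition (2) asks for some supply of weak bonds, which may be very small.

**Corollary.** *Let $\epsilon=+1$ with probability $p$ and $\epsilon=-1$ otherwise, where $(2p-1)^2<1/2$. The bounds (3) hold, and hence $\theta_S\le0$, in each of the following cases.*

1. *$J=\epsilon$ with probability $1-\eta$, and $J$ is uniform on $[-1,1]$ otherwise, for any $\eta\in(0,1]$. Here $[\Delta^2]\le C(p)\,\eta^{-2}$.*
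2. *$J=\epsilon+\sigma Z$, with $Z$ an independent standard Gaussian, for any $\sigma>0$.*
3. *$J$ is Gaussian with unit variance and mean $m$, where $|m|<\sqrt{\ln2}=0.83\ldots$*

In the first two cases take for $\nu$ the same law with $p=1/2$. Then $q$ is bounded, and Jensen's inequality gives $\int q^2d\mu\le1/(4p(1-p))<2$. In the third case take the centred Gaussian, for which $\int q^2d\mu=e^{m^2}$. Condition (2) holds with $\kappa=\eta$ in the first case. In the other two, the ratio of the density of $|J|$ to $\bar\nu$ is positive and continuous on $[0,\infty)$ and tends to infinity, so (2) holds as well.

Without any continuous part we obtain less.

**Theorem 2.** *For the unmodified $\pm J$ model with $0<(2p-1)^2<1/2$, one has $[\Delta^2]\le CL$ and $|[\Delta]|\le Ce^{-cL}$, with constants depending on $p$.*

To prove Theorem 1 we write $\Delta$ as a sum of local energy differences weighted by a flow on the dual lattice. On a connected set of $\nu$-distributed bonds, the cross terms in the square of such a sum have a favourable sign. If $\mu$ were a mixture containing $\nu$ with weight above $1/2$, these bonds would percolate and could carry the flow. For $\pm J$ couplings this happens only when $1/4<p<3/4$. We go further by using a mixture with *negative* weights.

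Below, $C$ and $c$ may change from line to line. Since $|\Delta|\le2\sum_{\rm seam}|J_e|$, we may assume $L\ge100$.

We may also assume that $\mu$ has a density. To see this, replace $J$ by $J\Theta$, with $\Theta$ independent and uniform on $[1-\zeta,1]$, in both $\mu$ and $\nu$. The new $q$ is a conditional expectation of the old one, so the integrals in (1) do not increase. Condition (2) survives with the same $\kappa$, because for each value of $\Theta\le1$ and each Borel set $B$,
$$
\nu(\Theta|J|\in B)\ge\kappa\,\Theta^{-1}\!\int_B\bar\nu(w/\Theta)\,dw\ge\kappa\int_B\bar\nu(w/\Theta)\,dw .
$$
Finally, $\Delta$ changes by at most $2\zeta\sum_e|J_e|$, so we can let $\zeta\to0$ at fixed $L$.

We begin with the matching description of the ground state [3]. The cylinder is a planar graph. The vertices of its dual are the plaquettes and the two end faces $t$ and $b$. We identify each bond $e$ with its dual edge and give it the weight $w_e=|J_e|$. For a set $F$ of dual edges, $w(F)$ is its total weight and $\partial F$ is the set of vertices where it has odd degree. Sums of sets are symmetric differences.

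Let $N$ be the set of negative bonds. The possible sets of unsatisfied bonds are exactly those $F$ with $\partial F=\partial N$, and the corresponding energy is $2w(F)-\sum_ew_e$. The seam is a dual path from $t$ to $b$. Put $T=\partial N+\{t\}$ and
$$
f(v)=\min\{w(F):\partial F=T+\{v\}\}.
$$
Then $\Delta=2(f(t)-f(b))$. Potentials of this kind were studied by Sebő [13].

Give each dual edge a reference orientation $e=(x,y)$ and set $u_e=f(y)-f(x)$. Clearly $|u_e|\le w_e$. A *flow of strength $s$* is a family of real numbers $i_e$ whose net outflow is $s$ at $t$, $-s$ at $b$, and zero elsewhere. For any such flow,
$$
\sum_e i_eu_e=-s\Delta/2 . \tag{4}
$$

Almost surely, different edge sets have different weights. The minimum defining $f(v)$ is then attained by a unique set $F_v$. For $e=(x,y)$ define
$$
G(e,e')=\frac{\partial u_e}{\partial w_{e'}}={\bf 1}(e'\in F_y)-{\bf 1}(e'\in F_x),\qquad \Gamma(e,e')=G(e,e')\,G(e',e).
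$$
Our first lemma is deterministic.

**Lemma 1.** *If different edge sets have different weights, then for all real numbers $\alpha_e$,*
$$
\sum_{e\ne e'}\alpha_e\alpha_{e'}\Gamma(e,e')\le\sum_e\alpha_e^2 .
$$

*Proof.* Let $e=(x,y)$. The set $F_x+F_y$ contains no cycle. Otherwise, adding that cycle to both $F_x$ and $F_y$ would preserve their total weight while strictly increasing each weight. Hence $F_x+F_y$ is a simple path $P$ from $x$ to $y$.

If $e\in P$, then $P=\{e\}$ and $G(e,e')=0$ for all $e'\ne e$. If $e\notin P$, then $e$ belongs to neither $F_x$ nor $F_y$, since belonging to both would give $f(y)<f(x)$ and $f(x)<f(y)$. In this case we call $e$ *closing* and define
$$
\gamma_e=P+\{e\},\qquad W_e=f(x)+f(y)+w_e .
$$
The sets $H=F_x$ and $H'=F_y+\{e\}$ both have boundary $T+\{x\}$. Their sum is the cycle $\gamma_e$, and their total weight is $W_e$.

Suppose $e\neq e'$ and $\Gamma(e,e')\ne0$. Then both edges are closing, $e'\in\gamma_e$ and $e\in\gamma_{e'}$. Orient $e'=(x',y')$ along $P$ for the moment, and let $Q$ be the part of $P$ from $x$ to $x'$. The sets $H+Q$ and $H'+Q$ have boundary $T+\{x'\}$ and total weight $W_e$. Exactly one of them contains $e'$, and removing $e'$ from it gives a set with boundary $T+\{y'\}$.

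It follows that $W_{e'}\le W_e$. By symmetry equality holds, so the two sets just constructed are $F_{x'}$ and $F_{y'}$. In particular $\gamma_{e'}=\gamma_e$.

If $e'\in H'$, then $G(e,e')=1$ and $e\in F_{y'}\setminus F_{x'}$, so $G(e',e)=1$. If $e'\in H$, both factors equal $-1$. Thus $\Gamma(e,e')=1$ with this orientation, in which $e$ and $e'$ point in opposite senses around the cycle. For arbitrary reference orientations we get
$$
\Gamma(e,e')=-o(e)\,o(e'),
$$
where $o=\pm1$ is the direction of an edge relative to a fixed orientation of the cycle.

Conversely, any two closing edges with the same cycle have $\Gamma\ne0$. The sum in the lemma therefore equals
$$
\sum_{e\ \rm closing}\alpha_e^2-\sum_\gamma\Big(\sum_{e:\,\gamma_e=\gamma}o(e)\,\alpha_e\Big)^2 . \qquad\square
$$

We next show that $\Gamma$ governs the correlations between two bonds. By (2) there is a function $g$ with $0\le g\le1/\kappa$ such that $g(w)\,\nu(|J|\in dw)=\bar\nu(w)\,dw$. Write $g_e=g(w_e)$ and split the energy difference as
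$$
u_e=A_e+B_e,\qquad B_e=g_e\,G(e,e). \tag{5}
$$
Both $|A_e|$ and $|B_e|$ are at most $(1+w_e)/\kappa$.

**Lemma 2.** *Let $e\ne e'$ lie in the same connected component of a set $D$ of dual edges. Let the couplings in $D$ be independent with law $\nu$, and let $E$ be the average over them. For almost all values of the remaining couplings,*
$$
E\,A_eA_{e'}=E\,B_eB_{e'}=E\,g_eg_{e'}\Gamma(e,e').
$$

*Proof.* For the second equality, fix all weights. The signs in $D$ are then fair and independent. Let $v$ be an end of $e$ and $v'$ an end of $e'$. Reversing the signs along a path in $D$ from $v$ to $v'$ preserves their law. It replaces $T$ by $T+\{v\}+\{v'\}$, and so exchanges $F_v$ and $F_{v'}$. Hence the events
$$
\{e\in F_v,\ e'\in F_{v'}\}\qquad\text{and}\qquad\{e\in F_{v'},\ e'\in F_v\}
$$
are equally likely. Sum over the four pairs $(v,v')$, with a minus sign for each initial end. This shows that $G(e,e)G(e',e')$ and $G(e',e)G(e,e')$ have the same mean. Now multiply by $g_eg_{e'}$ and average over the weights.

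For $A_eA_{e'}$, fix all signs and all weights except $w=w_e$ and $w'=w_{e'}$. The functions $U=u_e$ and $V=u_{e'}$ are Lipschitz in $(w,w')$, and $U(0,w')=V(w,0)=0$. With $g'=g(w')$, the claim is
$$
E\,(U-g\,\partial_1U)(V-g'\partial_2V)=E\,gg'\,\partial_2U\,\partial_1V . \tag{6}
$$
By (2), $\bar\nu$ decays at least exponentially. So if $\phi(0)=0$ and $d\phi/dw$ grows at most polynomially, Fubini's theorem gives the standard identity
$$
E\,\phi=\int\frac{d\phi}{dw}\,\bar\nu\,dw=E\,g\,\frac{d\phi}{dw}. \tag{7}
$$

Suppose first that $U$ and $V$ are smooth, with bounded first and second derivatives. Applying (7) in $w$ to $U\,(V-g'\partial_2V)$ turns the left side of (6) into
$$
E\,gU\,(\partial_1V-g'\partial_1\partial_2V).
$$
Applying (7) in $w'$ to $U\partial_1V$, which vanishes at $w'=0$, turns this into the right side of (6).

In general, extend $U$ to the plane as a function odd in $w$ and even in $w'$, and extend $V$ the other way round. Smooth both with a compactly supported kernel that is even in each variable. The boundary conditions are preserved, and the first derivatives stay bounded and converge almost everywhere. Equation (6) follows by dominated convergence. $\square$

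We now turn to the asymmetry. By (1) we can fix $\lambda\in(1/2,1)$ with $\lambda\int q^2d\mu\le1$. Consider an auxiliary percolation $\omega$ in which the bonds are independently *soft* ($\omega_e=1$) with probability $\lambda$ and *hard* ($\omega_e=0$) otherwise. We write ${\bf P}$ for its law and $\|\cdot\|_k$ for its $L^k$ norm.

Every function $h(\omega)$ is a multilinear polynomial in the $\omega_e$. Let $\tilde h(J)$ be the value of this polynomial at
$$
z_e=\lambda\,q(J_e).
$$
The numbers $z_e$ may exceed $1$, so $\tilde h$ need not be an average of values of $h$. It nevertheless obeys the $L^2$ bound that an average would. Comparing a noisy bond with an erased one in the $\chi^2$ sense is the idea of [11,12]. Moving multilinear polynomials between product spaces with matching moments is also a familiar device [14].

**Lemma 3.** *The map $h\mapsto\tilde h$ is linear and fixes constants. It is multiplicative on functions of disjoint sets of bonds. Moreover,*
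$$
[\tilde h^2]\le\|h\|_2^2,\qquad [(1+w_e)^2\,\tilde h^2]\le C\|h\|_2^2\quad\text{for each }e, \tag{8}
$$
*and, as signed measures,*
$$
\tilde h(J)\prod_e\mu(dJ_e)=\sum_\omega h(\omega)\prod_{e\ \rm soft}\lambda\nu(dJ_e)\prod_{e\ \rm hard}(\mu-\lambda\nu)(dJ_e). \tag{9}
$$

*Proof.* The algebraic statements follow from
$$
\tilde h=\sum_\omega h(\omega)\prod_ez_e^{\omega_e}(1-z_e)^{1-\omega_e}.
$$
So does (9), since $z_e\,\mu=\lambda\nu$.

The variables $z_e-\lambda$ are independent and centred. Their variance is $\lambda^2\int q^2d\mu-\lambda^2$, which is at most $\lambda(1-\lambda)$, the variance of $\omega_e$. Expanding $h$ in the orthogonal products of the $\omega_e-\lambda$ gives the first bound in (8).

For the second, write $h=h_0+(\omega_e-\lambda)h_1$, where $h_0$ and $h_1$ do not involve $\omega_e$. Then $\|h\|_2^2=\|h_0\|_2^2+\lambda(1-\lambda)\|h_1\|_2^2$. The functions $\tilde h_0$ and $\tilde h_1$ are independent of $J_e$, and $[(1+w_e)^2(1+z_e^2)]\le C$ by (1). Now apply the first bound to $h_0$ and $h_1$. $\square$

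It remains to find a good flow on the soft edges. We use Kesten's theorem [15]: for bond percolation on the square lattice at any density below $1/2$, the cluster of a site reaches distance $r$ with probability at most $Ce^{-cr}$. Distances below are measured in the maximum norm on the cylinder, and bonds are located at their midpoints.

**Lemma 4.** *There are an event ${\cal G}$, with ${\bf P}({\cal G}^c)\le Ce^{-cL}$, and a flow $i_e(\omega)$ of strength ${\bf 1}_{\cal G}$ with the following properties.*

*(a) The flow is supported on the soft dual cluster of $t$.*

*(b) $\|i_e\|_4\le C/L$. For each $n\in[0,L]$ there is a function $i_e^n$, depending only on bonds at distance less than $n$ from $e$, such that*
$$
\|i_e-i_e^n\|_4\le CL^{-1}e^{-cn}.
$$

*Proof.* For a site $a$ of the original lattice, let $R(a)$ be the largest distance from $a$ to a site of its hard cluster. The hard bonds have density $1-\lambda<1/2$, so ${\bf P}(R(a)\ge r)\le Ce^{-cr}$ for $r\le L/4$. Let ${\cal G}$ be the event that $R(a)<L/4$ for all $a$. A union bound gives the estimate on ${\cal G}^c$.

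When $R(a)<L/4$, let $\chi(a)$ be the smallest signed horizontal displacement from $a$ to a site of its cluster. For a bond from $a$ to $a'$ with horizontal step $\delta\in\{0,\pm1\}$, put
$$
j=\delta+\chi(a')-\chi(a).
$$
On ${\cal G}$, the quantity $j$ vanishes on hard bonds. It sums to zero around each plaquette and to $L$ along each row. After a quarter turn, $j/L$ is therefore a flow of strength $1$ on the soft dual edges.

The divergences of this flow sum to zero over each soft cluster, so $t$ and $b$ lie in the same cluster. Let $i$ be the restriction of the flow to that cluster, and set $i=0$ outside ${\cal G}$. This proves (a). Since $|j|\le1+R(a)+R(a')$, we also have $\|i_e\|_8\le C/L$.

For $20\le n\le L/4$, let $i_e^n$ be the value of $j/L$ on the dual edge $e$ if both of the following hold, and zero otherwise:

- both sites of the bond $e$ have $R<n/2$;
- $e$ is soft and is joined by a soft dual path to $t$, to $b$, or to a plaquette at distance at least $n/2$.

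This function has the required range of dependence, and $\|i_e^n\|_8\le C/L$.

It can differ from $i_e$ in only three ways. Either ${\cal G}$ fails, or one of the two radii is at least $n/2$, or ${\cal G}$ holds and the soft cluster of $e$ reaches distance $n/2$ without containing $t$ or $b$. In the last case, planar duality gives a hard circuit enclosing that cluster. Its diameter $k$ is at least $n/2-1$, and it passes within distance $k$ of $e$. This has probability at most $\sum_{k\ge n/2-1}Ck^2e^{-ck}$.

Altogether ${\bf P}(i_e\ne i_e^n)\le Ce^{-cn}$, and Hölder's inequality gives (b). For $n<20$ take $i^n_e=0$, and for $n>L/4$ take $i^n_e=i^{L/4}_e$. $\square$

We can now put the pieces together.

*Proof of Theorem 1.* By linearity, for every choice of couplings the numbers $\tilde\imath_e$ form a flow of strength $s=\widetilde{{\bf 1}_{\cal G}}$. By (8),
$$
[(1-s)^2]\le{\bf P}({\cal G}^c)\le Ce^{-cL}. \tag{10}
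$$
Equations (4) and (5) give
$$
-s\Delta/2=\sum_e\tilde\imath_eA_e+\sum_e\tilde\imath_eB_e . \tag{11}
$$

Let $Y$ stand for either $A$ or $B$. For $e\ne e'$ put $K_{ee'}=Y_eY_{e'}-g_eg_{e'}\Gamma(e,e')$, so that
$$
|K_{ee'}|\le2\kappa^{-2}(1+w_e)(1+w_{e'}).
$$
Expand the square and apply Lemma 1, sample by sample, with $\alpha_e=g_e\tilde\imath_e$. This gives
$$
\Big[\Big(\sum_e\tilde\imath_eY_e\Big)^2\Big]\le2\kappa^{-2}\sum_e[(1+w_e)^2\,\tilde\imath_e^{\,2}]+\sum_{e\ne e'}[\tilde\imath_e\tilde\imath_{e'}K_{ee'}]. \tag{12}
$$
There are fewer than $2L^2$ bonds. By (8) and Lemma 4(b), the first term on the right is at most $C\kappa^{-2}$.

For the second term, fix $e\neq e'$ and let $h=i_ei_{e'}$. If $h(\omega)\ne0$, then $e$ and $e'$ belong to the same soft cluster, by Lemma 4(a). Integrate $K_{ee'}$ against (9), taking the soft couplings first. By Lemma 2 every term vanishes, whatever the sign of $\mu-\lambda\nu$. Thus
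$$
[\tilde h\,K_{ee'}]=0. \tag{13}
$$

Let $d$ be the distance between $e$ and $e'$, and put $n=d/2$ and $h^n=i_e^ni_{e'}^n$. The two factors of $h^n$ depend on disjoint sets of bonds, so $\tilde h^n=\tilde\imath_e^{\,n}\tilde\imath_{e'}^{\,n}$. Therefore
$$
\tilde\imath_e\tilde\imath_{e'}-\tilde h=(\tilde\imath_e-\tilde\imath_e^{\,n})\,\tilde\imath_{e'}+\tilde\imath_e^{\,n}\,(\tilde\imath_{e'}-\tilde\imath_{e'}^{\,n})+(\tilde h^n-\tilde h).
$$
Lemma 4(b) and Hölder's inequality give $\|h^n-h\|_2\le CL^{-2}e^{-cn}$. Multiply each of the three terms by $(1+w_e)(1+w_{e'})$. By the Cauchy–Schwarz inequality and (8), each product has mean absolute value at most $CL^{-2}e^{-cn}$. Together with (13), this yields
$$
\big|[\tilde\imath_e\tilde\imath_{e'}K_{ee'}]\big|\le C\kappa^{-2}L^{-2}e^{-cd}.
$$
The sum over all pairs is at most $C\kappa^{-2}$. From (11) and (12) we conclude that $[s^2\Delta^2]\le C\kappa^{-2}$.

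To remove the factor $s$, note that $[\Delta^4]^{1/4}\le2L[J^4]^{1/4}$. By (10), the event $s<1/2$ has probability at most $Ce^{-cL}$. Hence
$$
[\Delta^2]\le4[s^2\Delta^2]+CL^2e^{-cL}\le C\kappa^{-2}.
$$

For the first moment, observe that reversing $J_e$ exchanges the values of $f$ at the two ends of $e$, and so reverses $u_e$. Since $i_e=0$ unless $e$ is soft, (9) and the symmetry of $\nu$ give $[\tilde\imath_eu_e]=0$. Therefore $[s\Delta]=0$ by (4). By (10),
$$
|[\Delta]|=|[(1-s)\Delta]|\le CLe^{-cL}.
$$
Decreasing $c$ completes the proof. $\square$

We finally consider the unmodified $\pm J$ model. Condition (2) fails here, but the comparison with percolation can still be made.

*Proof of Theorem 2.* Expand $\Delta=\sum_F\hat\Delta(F)\prod_{e\in F}J_e$ over sets $F$ of bonds of the original lattice. By gauge invariance, only sets with even degree at every site occur. Reversing the seam reverses $\Delta$, so each of these sets contains an odd number of seam bonds. Each therefore contains a circuit winding around the cylinder.

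Put $r=2p-1$. Let the $\xi_e$ be independent, equal to $1/r$ with probability $r^2$ and to $0$ otherwise. Let $h$ be the same polynomial evaluated at $\xi$, and let $\langle\cdot\rangle$ denote the average over $\xi$. The variables $\xi_e$ and $J_e$ have the same first two moments. Hence
$$
\langle h\rangle=[\Delta],\qquad\langle h^2\rangle=[\Delta^2],\qquad\sum_e\langle{\rm Var}_e\,h\rangle=\sum_e[{\rm Var}_e\,\Delta]\le8L^2,
$$
where ${\rm Var}_e$ is the variance in the variable on $e$ alone. The last bound holds because reversing one bond changes $\Delta$ by at most $4$.

Now $h=0$ unless the bonds with $\xi_e\ne0$ wind around the cylinder. Since $r^2<1/2$, the probability $\pi$ of such winding is at most $Ce^{-cL}$ [15]. The logarithmic Sobolev inequality for products of two-point laws [16] states that
$$
\big\langle h^2\ln\big(h^2/\langle h^2\rangle\big)\big\rangle\le C(r)\sum_e\langle{\rm Var}_e\,h\rangle .
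$$
By Jensen's inequality, the left side is at least $\langle h^2\rangle\ln(1/\pi)$. Thus $[\Delta^2]\le CL$ for large $L$, and for the remaining sizes after adjusting $C$. Finally, $|[\Delta]|\le(\pi[\Delta^2])^{1/2}$. $\square$

In summary, the domain wall energy of the two-dimensional bond-random model is bounded in mean square for bond distributions arbitrarily close to $\pm J$, at all concentrations $0.1465\le p\le0.8535$. In this range the absence of a positive stiffness exponent, inferred in [5,6] from finite samples, holds for all sizes. The bound improves the order $L$ of [9] to a constant and needs no symmetry of the couplings. In case 1 of the Corollary the constant is at most $C(p)\eta^{-2}$, so $\theta_S\le0$ persists even if the fraction $\eta$ of weak bonds tends to zero more slowly than every power of $L$.

Several parts of the numerical picture remain unproved. For the unmodified $\pm J$ model we have only $\theta_S\le1/2$, and we have not treated the site-random model. We have not shown that $\theta_S$ is strictly negative for continuous distributions. The step from $\theta_S\le0$ to the absence of order at positive temperature rests on the usual scaling argument [2] and is not part of our theorems. Finally, our range ends about $0.04$ below $p_c$, and this gap contains the narrow phase proposed in [4]. The limit comes from the first inequality in (1), which compares $\mu$ and $\nu$ one bond at a time. A comparison of whole blocks, modulo gauge transformations, may be a way to narrow the gap.
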